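# Slow decorrelations for interlacing Brownian motions in 2+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Warren's process, the triangular array of Brownian motions in which each level is reflected at the level below. It is a growth model in the anisotropic KPZ class, and its bulk fluctuations were known only along space-like paths. We prove that they are frozen along the characteristics. A fluctuation of wavelength $\ell$ survives for a time $\ell^{2-\varepsilon}$ and, on time average, is lost after $\ell^{2+\varepsilon}$. Thus the dynamical exponent is $2$. As a consequence, linear statistics at arbitrary levels and times converge jointly to those of a single Gaussian free field. This proves the Brownian version, for linear statistics, of a conjecture of Borodin and Ferrari.

## 1. Introduction

A basic model of interlacing diffusions, due to Warren [21], is the array $X^n_k(t)$, $1\le k\le n$, which starts at the origin and solves

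$$dX^n_k=dB^n_k+d\Lambda^{n,-}_k-d\Lambda^{n,+}_k. \tag{1.1}$$

The $B^n_k$ are independent standard Brownian motions. The nondecreasing processes $\Lambda^{n,-}_k$ and $\Lambda^{n,+}_k$ keep $X^n_k$ above $X^{n-1}_{k-1}$ and below $X^{n-1}_k$, and they grow only at contact. Barriers with an index out of range are absent. Level $n$ feels level $n-1$ but does not act back on it.

The outermost particles $X^n_1$ are Brownian motions with one-sided collisions, a model in the one-dimensional KPZ class. For periodic initial data, Ferrari, Spohn and Weiss [16] determine their fluctuations at different times in two steps. They first solve the problem at one time, by lifting it to a measure on interlacing arrays. They then show that fluctuations are carried almost unchanged along the characteristics, a property called slow decorrelation [10, 14]. The full space–time limit of the outermost particles is by now known to be the directed landscape [11].

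Less is known in the interior of the array. There (1.1) describes a growing two-dimensional surface. It is the diffusive limit [17] of the lattice dynamics of Borodin and Ferrari [6], the standard example of the anisotropic KPZ class. For this class Wolf [22] predicted logarithmic fluctuations and dynamical exponent $2$.

The correlations are determinantal along *space-like* paths, on which the level decreases as time increases. On such paths Borodin and Ferrari proved convergence to a Gaussian free field. They conjectured that the same field describes all space–time points [6, Conjecture 1.4]. The determinantal formulas alone cannot decide this. The corners of a Hermitian Brownian motion have the same law as (1.1) along space-like paths [15], yet their limit elsewhere differs from the conjectured one [4].

The predicted behavior was established for a Gaussian degeneration of the model, whose dynamics is linear [5]. For the lattice model in a stationary state there is a logarithmic upper bound on the fluctuations [20]. For the regularized anisotropic KPZ equation, the diffusivity is known to diverge logarithmically [9]. To our knowledge, neither the conjecture nor the dynamical exponent has been obtained for (1.1) or for its lattice version.

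Our argument in $2+1$ dimensions has two steps, as does that of [16]. The limit at one time is available [3], so the task is to prove slow decorrelation; see Theorem 2.3. This yields the space–time free field, Theorem 2.4. A converse estimate, Theorem 2.5, identifies the dynamical exponent. We do not treat the lattice model, nor moments of the height at single points, which is the form in which the conjecture is stated in [6].

The one-dimensional proofs of slow decorrelation rest on superadditivity of last passage times, which is not available for interior particles. Instead we write the collision force as the boundary term of an integration by parts on the interlacing array. For a suitable vector field, the divergence is the transport along characteristics. The remainder is small because the eigenvectors of two corners of a random matrix are delocalized with respect to each other. This is a quantitative Boltzmann–Gibbs principle in the sense of [7], and we exploit it by an energy estimate in the style of Kipnis and Varadhan [19].

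## 2. Model and main results

Reflection between two continuous barriers is given by the Skorokhod map of [8]. Iterating it over the levels constructs (1.1) as a strong solution, for any interlacing initial array. The first $N$ levels form a Markov process in the cone

$$\mathbb{GT}_N=\{x:\ x^n_k\le x^{n-1}_k\le x^n_{k+1},\ 1\le k<n\le N\}.$$

The Skorokhod map is nondecreasing in the starting point and in both barriers, and it commutes with translations. Hence the process is *attractive*, as in [16, Proposition 2.6]: if the initial coordinates of two solutions with the same noise differ by at most $M$, they do so at all times.

We write $V(x)=\prod_{i<j}(x_j-x_i)$.

**Proposition 2.1** ([21], [2]). *Particles on the same level never meet at positive times. At time $t$ the first $N$ levels have a density on $\mathbb{GT}_N$ proportional to $V(x^N)e^{-|x^N|^2/2t}$. This is the joint law of the eigenvalues of the upper left corners $H_1,\dots,H_N$ of a GUE matrix with $\mathbb E|H_{ij}|^2=t$.*

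The height function is $h(x,n,t)=\#\{k:X^n_k(t)>x\}$. For nonreal $z$ we set, with the principal logarithm,

$$Z_n(t,z)=\sum_{k=1}^n\log\big(z-X^n_k(t)\big),\qquad G_n(t,z)=\partial_zZ_n(t,z).$$

Then $\pi^{-1}\operatorname{Im}Z_n(t,x+i\ell)$ is the height function smoothed by the Poisson kernel of width $\ell$. We take $n$ and $t$ of the order of a large parameter $L$. Level $n$ then fills the interval $[-2\sqrt{nt},2\sqrt{nt}]$, with spacing of order one in the bulk. The characteristics are the rays through the origin of $(x,n,t)$-space.

**Definition 2.2.** Fix $\kappa\in(0,1)$. A triple $(n,t,z)$ is *regular* if

$$n,t\in[\kappa L,L/\kappa],\qquad \operatorname{Im}z\ge L^\kappa,\qquad |z|\le L/\kappa,\qquad |z\pm2\sqrt{nt}|\ge\kappa L .$$

It is *in the bulk* if in addition $|\operatorname{Re}z|\le2\sqrt{nt}-\kappa L$.

For complex random variables, $\|A\|^2=\mathbb E|A|^2$ and $\operatorname{Var}A=\|A-\mathbb EA\|^2$.

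*Slow decorrelations.* Our first main result bounds the change along a characteristic.

**Theorem 2.3.** *For all $\varepsilon,\kappa>0$ there is a constant $C$ with the following property. Let $(N,t,z)$ be regular, $\ell=\operatorname{Im}z$, $\kappa L\le s\le t-1$ and $n=\lceil Ns/t\rceil$. Then*

$$\operatorname{Var}\Big(Z_N(t,z)-Z_n\big(s,\tfrac st z\big)\Big)\le CL^\varepsilon\,\frac{\sqrt{t-s}}{\ell}. \tag{2.1}$$

By Cauchy's formula the same bound holds for $\ell G_N(t,z)-\frac st\,\ell G_n(s,\frac st z)$. In the bulk, $\ell G_N$ has mesoscopic fluctuations of order one [18]. These are therefore frozen for times up to $\ell^2L^{-3\varepsilon}$.

*Space–time limit process.* Let $T_j$ be the Chebyshev polynomials of the first kind. For $\nu,\tau>0$ and $j\ge1$, let $Y_j(\nu,\tau)$ be the centered version of

$$\sum_k T_j\Big(\frac{X^{\lfloor\nu L\rfloor}_k(\tau L)}{2L\sqrt{\nu\tau}}\Big).$$

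**Theorem 2.4.** *As $L\to\infty$, the family $Y_j(\nu,\tau)$ converges in finite-dimensional distributions, with no ordering of levels or times, to a centered Gaussian family with covariance*

$$\delta_{jj'}\,\frac j4\left(\frac{\min(\nu/\tau,\,\nu'/\tau')}{\max(\nu/\tau,\,\nu'/\tau')}\right)^{j/2}. \tag{2.2}$$

To interpret (2.2), put $\Omega=(x+i\sqrt{4\nu\tau-x^2})/2\tau$, so that $|\Omega|^2=\nu/\tau$. Then (2.2) results from assigning to the heights $h(xL,\nu L,\tau L)$ the covariance

$$-\frac1{2\pi^2}\log\left|\frac{\Omega-\Omega'}{\Omega-\overline{\Omega'}}\right| .$$

The limit is thus one Gaussian free field on the upper half-plane, composed with $\Omega$. This is the form predicted in [6].

*Dynamical exponent.* The time scale $\ell^2$ cannot be improved, along the characteristic or along any other curve.

**Theorem 2.5.** *For all $\varepsilon,\kappa>0$ there is a constant $C$ with the following property. For $r\in[t-T,t]$, let $(n_r,r,z_r)$ be a measurable family of regular triples in the bulk with $\kappa\ell\le\operatorname{Im}z_r\le\ell$. Then every square integrable function $\Phi$ of the configuration at time $t$ satisfies*

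$$\frac1T\int_{t-T}^t\big|\operatorname{Cov}\big(\ell G_{n_r}(r,z_r),\Phi\big)\big|^2dr\le CL^\varepsilon\Big(\frac{\ell}{\sqrt T}+\frac1\ell\Big)\operatorname{Var}\Phi . \tag{2.3}$$

The factors $L^\varepsilon$ leave room for logarithmic corrections of the kind found in [9].

Section 3 reduces the dynamics to a problem at fixed time, which is treated in Sections 4 and 5. The theorems are proved in Section 6. The bound on eigenvectors is in the Appendix.

## 3. Local times and an energy estimate

Fix $N$ and $0<s<t$. Each local time $\Lambda$ in (1.1) belongs to a face $\{g=0\}$ of $\mathbb{GT}_N$, where $g=x^n_k-x^{n-1}_{k-1}$ or $g=x^{n-1}_k-x^n_k$. At a fixed time we write

$$\mathbb E[\psi\,\delta(g)]=\lim_{\rho\downarrow0}\mathbb E[\psi\,\rho^{-1}e^{-g/\rho}],$$

which is the integral over the face of $\psi$ times the density. A *test function* is a Lipschitz function on $\mathbb{GT}_N$ that is $C^1$ in the interior.

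**Lemma 3.1.** *For continuous $\psi$ of polynomial growth,*

$$\mathbb E\int_s^t\psi(r,X(r))\,d\Lambda(r)=\int_s^t\mathbb E[\psi(r,X(r))\,\delta(g)]\,dr .$$

*Proof.* We use induction on the level $n$ of the reflected particle. The gap $g$ is a Brownian motion of variance $2$, plus $\Lambda$, plus a signed sum of other local times.

None of the others grows on $\{g=0\}$. For the opposite local time of the same particle, this is because the particles of level $n-1$ do not meet. For the local times of the barrier it follows from the induction hypothesis, since two faces intersect in a set of zero surface measure.

Itô's formula for $\rho(1-e^{-g/\rho})$ now gives

$$\int_s^{r}\rho^{-1}e^{-g/\rho}\,dr'=\int_s^{r}e^{-g/\rho}\,dg+O(\rho)\longrightarrow\Lambda(r)-\Lambda(s)$$

in probability as $\rho\downarrow0$. The left side has bounded expectation, so $\Lambda(t)-\Lambda(s)$ is integrable by Fatou's lemma. Once this is known for all faces of level $n$, the convergence holds in $L^1$. The claim follows for bounded $\psi$. It is an equality of two measures with Gaussian tails, so it extends to $\psi$ of polynomial growth. ∎

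**Lemma 3.2.** *Let $\Phi$ be Lipschitz on $\mathbb{GT}_N$, and put $u_r(x)=\mathbb E[\Phi(X(t))\mid X(r)=x]$. For $r<t$, $u_r$ is a test function, and $du_r(X(r))=\nabla u_r\cdot dB$. In particular,*

$$\int_s^t\|\nabla u_r(X(r))\|^2dr\le\operatorname{Var}\Phi(X(t)). \tag{3.1}$$

*Proof.* By attractiveness, $u_r$ is Lipschitz uniformly in $r$, and $u$ is jointly continuous. In the interior of the cone $X$ moves as a free Brownian motion. So $u$ solves the backward heat equation there and is smooth.

The martingale $u_r(X(r))$ is a stochastic integral with respect to $B$. During each excursion of $X$ into the interior, Itô's formula identifies the integrand as $\nabla u_r$. The remaining times have Lebesgue measure zero, because $X(r)$ has a density. ∎

Let $F(r,x)$ be smooth, with bounded first and second derivatives in $x$, and with $\partial_rF$ of at most linear growth. Its drift at time $r$, tested against $v$, is

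$$\mathcal A_r(v)=\mathbb E\big[v\,(\partial_r+\tfrac12\Delta)F\big]+\sum_{n,k}\mathbb E\Big[v\,\frac{\partial F}{\partial x^n_k}\big(\delta(x^n_k-x^{n-1}_{k-1})-\delta(x^{n-1}_k-x^n_k)\big)\Big]. \tag{3.2}$$

**Proposition 3.3.** *Suppose that $|\mathcal A_r(v)|\le\alpha(r)\|v\|+\beta(r)\|\nabla v\|$ for all $r\in(s,t)$ and all test functions $v$ with $\mathbb Ev(X(r))=0$. Then, with a universal constant $C$,*

$$\operatorname{Var}\big(F(t,X(t))-F(s,X(s))\big)\le C\Big(\int_s^t\alpha\,dr\Big)^2+C\int_s^t\big(\beta^2+\|\nabla F\|^2\big)\,dr .$$

*Proof.* Take $\Phi=F(t,\cdot)$ in Lemma 3.2, and let $w_r=u_r-F(r,\cdot)$, evaluated at $X(r)$. Then $w_t=0$. By Itô's formula and the two lemmas,

$$\frac d{dr}\operatorname{Var}w_r=\|\nabla w_r\|^2-2\operatorname{Re}\mathcal A_r(\bar w_r-\mathbb E\bar w_r)\ge\tfrac12\|\nabla w_r\|^2-2\beta^2-2\alpha\sqrt{\operatorname{Var}w_r}.$$

Integrating backward from $t$ gives

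$$\sup_r\operatorname{Var}w_r+\int_s^t\|\nabla w_r\|^2dr\le C\Big(\int_s^t\alpha\,dr\Big)^2+C\int_s^t\beta^2\,dr.$$

It remains to note that $F(t,X(t))-F(s,X(s))=w_s+\int_s^t(\nabla w_r+\nabla F)\cdot dB$. ∎

## 4. Structure of the distribution at fixed time

Fix a time $r$, and realize the array through the corners $H_n$ of Proposition 2.1. Let $e^n_j$ be the unit eigenvector of $H_n$ with eigenvalue $x^n_j$, padded with zeros when needed. Define

$$Q^n_{kj}=|\langle e^{n-1}_k,e^n_j\rangle|^2,\qquad Q^{m,n}=Q^{m+1}\cdots Q^n,\qquad Q^{n,n}=I.$$

These matrices have row sums $1$ and column sums at most $1$. For a vector $\eta$ indexed by level $n-1$, let $\mathbf Q\eta$ be the array with component $Q^{m,n-1}\eta$ on each level $m\le n-1$, and zero on the higher levels.

Now fix $n\ge2$, and abbreviate $x=x^n$ and $y=x^{n-1}$. For a vector field $\eta=\eta(x,y)$ on level $n-1$, put

$$\operatorname{div}\eta=\frac1{V(y)}\sum_j\partial_{y_j}\big(V(y)\eta_j\big).$$

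**Proposition 4.1.** *Suppose that the functions $V(y)\eta_j$ are smooth up to the boundary and, together with their derivatives, of polynomial growth. Then every test function $v$ satisfies*

$$\sum_j\mathbb E\big[v\,\eta_j\big(\delta(x_{j+1}-y_j)-\delta(y_j-x_j)\big)\big]=\mathbb E[v\operatorname{div}\eta]+\mathbb E[\nabla v\cdot\mathbf Q\eta]. \tag{4.1}$$

*Proof.* We use Anderson's change of variables [1]. Define weights $p^m$ by

$$\frac{\det(z-H_{m-1})}{\det(z-H_m)}=\sum_i\frac{p^m_i}{z-x^m_i},\qquad p^m_i=|e^m_i(m)|^2 .$$

Given the levels $m,\dots,N$, level $m-1$ has a density proportional to $V(x^{m-1})$ on the interlacing box. The map $x^{m-1}\mapsto p^m$ has Jacobian $V(x^{m-1})/V(x^m)$, so $p^m$ is uniform on the simplex. Hence $p^2,\dots,p^{n-1}$ are independent of $x^{n-1},\dots,x^N$. We use them as coordinates for the levels below $n-1$.

Moving the eigenvalues of $H_m$ with fixed eigenvectors keeps $p^m$ fixed. First order perturbation theory then gives $\partial x^{m-1}_k/\partial x^m_j=Q^m_{kj}$. In particular $Q^m$ is a function of the array. By the chain rule, in the new coordinates,

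$$\sum_j\eta_j\,\partial_{y_j}v=\nabla v\cdot\mathbf Q\eta .$$

Now integrate $\partial_{y_j}(V(y)\eta_jv)$ over $y_j\in[x_j,x_{j+1}]$ and sum over $j$. ∎

**Lemma 4.2.** *$Q^{m,n}_{kj}$ is the conditional expectation of $|\langle e^m_k,e^n_j\rangle|^2$ given the array.*

*Proof.* Conjugate $H_N$ by the unitary matrix that multiplies the vectors $e^{m+1}_i$ by independent uniform phases and fixes the remaining coordinates. This preserves the law of $H_N$, the corner $H_{m+1}$ and the spectra of all corners. Averaging over the phases replaces $|\langle e^m_k,e^n_j\rangle|^2$ by $\sum_iQ^{m+1}_{ki}|\langle e^{m+1}_i,e^n_j\rangle|^2$. The claim follows by induction on $n-m$. ∎

We next choose the vector field. Fix $z$ with $\ell=\operatorname{Im}z>0$, and write $\phi_j=1/(y_j-z)$ and $G=G_{n-1}(r,z)=-\sum_j\phi_j$. Schur's complement formula gives

$$S:=\frac{\det(z-H_n)}{\det(z-H_{n-1})}=z-a+r\sum_j\xi_j\phi_j. \tag{4.2}$$

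Here $a=H_{nn}$ is a centered Gaussian of variance $r$, and the $\xi_j$ are standard exponentials. These variables are independent of each other and of $H_{n-1}$. If $P$ and $R$ are the characteristic polynomials of $H_n$ and $H_{n-1}$, then

$$r\xi_j=-P(y_j)/R'(y_j). \tag{4.3}$$

Thus $V(y)\xi_j$ is a polynomial that vanishes when $y_j$ touches a particle of level $n$.

Let $\bar G_n(z)=(z-\sqrt{z^2-4nr})/2r$ be the Stieltjes transform of the semicircle law of mass $n$ and radius $2\sqrt{nr}$. Put

$$\bar G=\bar G_{n-1}(z),\qquad \bar S=z-r\bar G=\frac{n-1}{\bar G},\qquad D=G-\bar G,$$

$$\sigma=\frac S{\bar S}-1,\qquad\chi(\sigma)=\frac{\log(1+\sigma)}\sigma,\qquad U=\sum_j\xi_j\phi_j^2 .$$

Both $S$ and $\bar S$ have imaginary part at least $\ell$. By $\log(1+\sigma)$ we mean $\log S-\log\bar S=Z_n-Z_{n-1}-\log\bar S$. Products of vectors are taken componentwise, and $G'=\partial_zG$.

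**Proposition 4.3.** *We have $\operatorname{div}\phi=\frac12G'-\frac12G^2$ and*

$$\operatorname{div}(\xi\phi\chi)=\frac{n-1}r\,(Z_n-Z_{n-1})+\frac{\bar S}r\,G+W_n, \tag{4.4}$$

*where, up to a deterministic constant,*

$$W_n=\frac{\bar S}r\big((1+\sigma)\chi-1\big)D-(1+\sigma)\chi'(\sigma)\,U. \tag{4.5}$$

*Proof.* The first formula follows from

$$\operatorname{div}\phi=G'+\sum_{j\ne k}\frac{\phi_j}{y_j-y_k}=G'-\frac12\sum_{j\ne k}\phi_j\phi_k .$$

For the second, note that $V(y)/R'(y_j)$ does not depend on $y_j$. So (4.3) and an integration by parts give

$$r\operatorname{div}(\xi\phi)=-\oint\frac{d\zeta}{2\pi i}\,\frac1{R(\zeta)}\,\partial_\zeta\frac{P(\zeta)}{\zeta-z}=-\oint\frac{d\zeta}{2\pi i}\,\frac{P(\zeta)R'(\zeta)}{R(\zeta)^2(\zeta-z)}=SG-(n-1).$$

The contour encloses the $y_j$ but not $z$, and we evaluated the residues at $z$ and at infinity. Since $\partial_{y_j}\sigma=-(1+\sigma)\phi_j$, we obtain

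$$\operatorname{div}(\xi\phi\chi)=\frac\chi r\big(SG-(n-1)\big)-(1+\sigma)\chi'(\sigma)\,U.$$

Now insert $SG-(n-1)=(n-1)\sigma+\bar S(1+\sigma)D$. ∎

The field that will represent the collisions of level $n$ with level $n-1$ is

$$\eta^n_j=\phi_j\,(1-\xi_j\chi). \tag{4.6}$$

It equals $\phi_j$ at contact, and it is nearly centered given $H_{n-1}$.

## 5. Asymptotic analysis

For deterministic $B$ we write $A\prec B$ if, for all $p$ and $\varepsilon>0$,

$$(\mathbb E|A|^p)^{1/p}\le C_{p,\varepsilon,\kappa}\,L^\varepsilon B$$

uniformly in the parameters. This relation is preserved by products, sums, conditional expectations and maxima over polynomially many terms. The value of $\kappa$ may decrease from line to line.

Let $n$ and $r$ be of order $L$. Let $\gamma_j$ be the quantiles of the semicircle law of mass $n$, and put

$$\omega_j=\big(n/\min(j,n+1-j)\big)^{1/3}.$$

The rigidity theorem [13, Theorem 2.2] states that $x^n_j-\gamma_j\prec\omega_j$. It also states that the supremum distance between the counting function of level $n$ and that of the semicircle law is $\prec1$. For regular $(n,r,z)$ with $\ell=\operatorname{Im}z$, an integration by parts yields

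$$Z_n-\mathbb EZ_n\prec1,\qquad G_n-\bar G_n\prec\ell^{-1},\qquad G_n'-\bar G_n'\prec\ell^{-2}. \tag{5.1}$$

Moreover $|\bar G_n'|\le C/L$, and $|\bar S|$ is of order $L$.

Rigidity on level $n-1$ also gives $|\phi_j|\prec|z-\gamma_j|^{-1}$. Since $z$ stays away from the edges and $\sum_j\omega_j^2\le CL$, it follows that

$$\sum_j\omega_j^2|\phi_j|\prec1,\qquad\sum_j\omega_j^2|\phi_j|^2\prec\ell^{-1}. \tag{5.2}$$

The next bound is proved in the Appendix.

**Proposition 5.1.** *For $n$ and $r$ of order $L$, and all $m\le n$,*

$$|\langle e^m_k,e^n_j\rangle|^2\prec\frac{\omega_j^2}{n-m+1}.$$

Call an $H_n$-measurable variable $A_n$ *negligible* if there is a deterministic $\bar A_n$ with

$$A_n-\bar A_n\prec\ell^{-3/2},\qquad\mathbb E[A_n\mid H_{n-1}]-\bar A_n\prec\ell^{-2}.$$

Martingale differences are orthogonal. So for negligible $A_n$ and weights $c_n\ge0$ with $\sum c_n\le1$,

$$\operatorname{Var}\sum_nc_nA_n\prec\ell^{-3}\sum_nc_n^2+\ell^{-4}. \tag{5.3}$$

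**Proposition 5.2.** *Let $(n,r,z)$ be regular and $\ell=\operatorname{Im}z$.*

1. *$\log(1+\sigma)\prec\ell^{-1/2}$ and $\mathbb E[\log(1+\sigma)\mid H_{n-1}]\prec\ell^{-1}$.*
2. *$W_n$ and $G_n-G_{n-1}$ are negligible.*
3. *$\|\mathbf Q\eta^n\|\prec\ell^{-1/2}$, $\ \|\mathbf Q\,\mathbb E[\eta^n\mid H_{n-1}]\|\prec\ell^{-1}$ and $\|\mathbf Q(\xi\phi\chi)\|\prec1$.*

*Proof.* By (4.2),

$$\bar S\sigma=-rD-a+r\sum_j(\xi_j-1)\phi_j. \tag{5.4}$$

Together with (5.1) and (5.2), this gives $\sigma\prec\ell^{-1/2}$ and $\mathbb E[\sigma\mid H_{n-1}]\prec\ell^{-1}$.

Since $\ell\ge L^\kappa$, the probability that $|\sigma|>1/2$ is smaller than any power of $L$. Let $\theta$ be any of the functions

$$\log(1+\sigma),\quad\chi,\quad(1+\sigma)\chi,\quad(1+\sigma)\chi',\quad(1+\sigma)^{-1}.$$

Each has moments of polynomial size, because $\operatorname{Im}S\ge\ell$. Hence $\theta(\sigma)-\theta(0)-\theta'(0)\sigma\prec\ell^{-1}$, and therefore

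$$\theta(\sigma)-\theta(0)\prec\ell^{-1/2},\qquad\mathbb E[\theta(\sigma)-\theta(0)\mid H_{n-1}]\prec\ell^{-1}. \tag{5.5}$$

This proves (1).

For (2), write $U=-G'+\sum_j(\xi_j-1)\phi_j^2$. As $\sum_j|\phi_j|^4\prec\ell^{-3}$, the variable $U$ is negligible, with constant $-\bar G'=O(1/L)$. By (5.5), the variables $(\theta(\sigma)-\theta(0))D$, $\ \theta(\sigma)U$ and $\theta(\sigma)/L$ are negligible too. This covers (4.5). It also covers

$$G_n-G_{n-1}=\frac{\partial_zS}S=\frac{1+rU}{\bar S(1+\sigma)} .$$

For (3), write $|\mathbf Q\eta|^2=\sum_{j,j'}K_{jj'}\eta_j\bar\eta_{j'}$. The matrix $K$ has nonnegative entries and is $H_{n-1}$-measurable. By the bound on column sums, Lemma 4.2 and Proposition 5.1,

$$K_{jj'}=\sum_{m\le n-1}\sum_kQ^{m,n-1}_{kj}Q^{m,n-1}_{kj'}\le\sum_{m\le n-1}\max_kQ^{m,n-1}_{kj}\prec\omega_j^2 .$$

With (5.2) this gives

$$\sum_jK_{jj}|\phi_j|^2\prec\ell^{-1},\qquad\sum_{j,j'}K_{jj'}|\phi_j||\phi_{j'}|\prec1. \tag{5.6}$$

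The second bound shows that $\|\mathbf Q(f\phi)\|\prec B$ whenever $\max_j|f_j|\prec B$. Taking $f_j=\xi_j\chi$ gives the last claim.

Next, $\eta^n=(1-\xi)\phi-(\chi-1)\xi\phi$. Since the $\xi_j$ are independent, the first term contributes $\mathbb E\sum_jK_{jj}|\phi_j|^2\prec\ell^{-1}$ to the squared norm. For the second term we have $(\chi-1)\xi_j\prec\ell^{-1/2}$. This gives the first claim.

Finally, (5.4) gives $\mathbb E[\xi_j\sigma\mid H_{n-1}]=r(\phi_j-D)/\bar S\prec\ell^{-1}$. Thus $\mathbb E[(\chi-1)\xi_j\mid H_{n-1}]\prec\ell^{-1}$, which gives the middle claim. ∎

## 6. Slow decorrelations and the space–time limit

*Proof of Theorem 2.3.* Put $T=t-s$. By (5.1) we may assume that $T\le\ell^2$. For $r\in[s,t]$ let $z_r=zr/t$ and

$$F(r,X(r))=\sum_{m=1}^Nc_m(r)\,Z_m(r,z_r),\qquad c_m(r)=\binom{N-1}{m-1}\Big(\frac rt\Big)^{m-1}\Big(1-\frac rt\Big)^{N-m}.$$

Then $F(t,X(t))=Z_N(t,z)$. The binomial weights solve the discrete transport equation

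$$r\,\partial_rc_m=(m-1)c_m-m\,c_{m+1}. \tag{6.1}$$

Their variance is of order $t-r$, so

$$\sum_mc_m(r)^2\le C(1+t-r)^{-1/2}. \tag{6.2}$$

The indices with $|m-Nr/t|>L^{2/3}$ carry total weight at most $Ce^{-cL^{1/3}}$. All the variables below have moments of polynomial size, so these indices can be disregarded in the estimates. For the other indices, the triple $(m,r,z_r)$ is regular and $\operatorname{Im}z_r$ is of order $\ell$.

We compute the drift (3.2). The collision term of level $m$ is $c_m$ times the left side of (4.1) with $\eta=\eta^m$. By (6.1),

$$\sum_m(\partial_rc_m)Z_m=\sum_mc_m\,\frac{m-1}r\,(Z_m-Z_{m-1}).$$

Hence

$$\mathcal A_r(v)=\mathbb E\Big[v\sum_mc_mA_m\Big]+\mathbb E\Big[\nabla v\cdot\sum_mc_m\mathbf Q\eta^m\Big], \tag{6.3}$$

where

$$A_m=\frac{m-1}r(Z_m-Z_{m-1})+\frac{z_r}rG_m+\frac12G_m'+\operatorname{div}\eta^m .$$

Insert Proposition 4.3 and $\bar S=z_r-r\bar G$. The terms $Z_m-Z_{m-1}$ cancel, and so do the terms linear in $D$. What remains is

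$$A_m=\frac{z_r}r(G_m-G_{m-1})+\frac12(G_m'+G_{m-1}')-\frac12D^2+\frac12\bar G^2-W_m .$$

By (5.1) and Proposition 5.2(2), $A_m$ is negligible. So by (5.3) and (6.2), for centered $v$ the first term of (6.3) is at most $\alpha(r)\|v\|$, with

$$\alpha(r)\prec\ell^{-3/2}(1+t-r)^{-1/4}+\ell^{-2}.$$

The map $\mathbf Q$ acting on $\eta^m$ is $H_{m-1}$-measurable. Therefore the arrays $\mathbf Q(\eta^m-\mathbb E[\eta^m\mid H_{m-1}])$ are orthogonal for different $m$. By Proposition 5.2(3), the second term of (6.3) is at most $\beta(r)\|\nabla v\|$, with

$$\beta(r)^2\prec\ell^{-1}(1+t-r)^{-1/2}+\ell^{-2}.$$

By (5.2), $\|\nabla F\|^2$ obeys the same bound. Proposition 3.3 now gives

$$\operatorname{Var}\big(Z_N(t,z)-F(s,X(s))\big)\prec\frac{T^{3/2}}{\ell^3}+\frac{T^2}{\ell^4}+\frac{\sqrt T}\ell+\frac T{\ell^2}\le\frac{4\sqrt T}\ell .$$

It remains to remove the average over levels at time $s$. Proposition 5.2(1) and the orthogonality of martingale differences give

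$$\operatorname{Var}\big(Z_m(s,z_s)-Z_n(s,z_s)\big)\prec\frac{|m-n|}\ell+\frac{|m-n|^2}{\ell^2}.$$

Since $\sum_mc_m(s)|m-n|^2\le CT$, we get $\operatorname{Var}(F(s,X(s))-Z_n(s,z_s))\prec\sqrt T/\ell$. This proves (2.1). ∎

*Proof of Theorem 2.4.* At a single time the statement is Borodin's theorem [3] for GUE corners. It says that the centered Chebyshev statistics of levels $n_i\sim\nu_iL$ converge jointly to Gaussian variables with covariance $\delta_{jj'}\frac j4(\min(\nu,\nu')/\max(\nu,\nu'))^{j/2}$. We move all observables to one time.

Let $\tau_0$ be smaller than each of the finitely many times involved. For one pair $(\nu,\tau)$ put $N=\lfloor\nu L\rfloor$, $t=\tau L$, $s=\tau_0L$ and $n=\lceil Ns/t\rceil$. Let $f$ be a polynomial. Outside an event whose probability is smaller than any power of $L$, the difference

$$\sum_kf\big(X^N_k(t)/L\big)-\sum_kf\big(\tfrac tsX^n_k(s)/L\big) \tag{6.4}$$

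equals a deterministic constant plus

$$-\frac1{2\pi iL}\oint_{|z|=3\sqrt{Nt}}f'(z/L)\Big(Z_N(t,z)-Z_n\big(s,\tfrac stz\big)\Big)\,dz .$$

On the part of the circle where $|\operatorname{Im}z|\ge L^{3/4}$, Theorem 2.3 bounds the standard deviation of the contribution by $L^{-1/8+\varepsilon}$. On the rest of the circle, rigidity bounds it by $L^{-1/4+\varepsilon}$. So the variance of (6.4) tends to zero.

Choose $f(x)=T_j(x/2\sqrt{\nu\tau})$. Then $Y_j(\nu,\tau)$ is asymptotically equal to the Chebyshev statistic at time $\tau_0L$ on a level $n\sim(\nu\tau_0/\tau)L$. The fixed time theorem gives (2.2). ∎

*Proof of Theorem 2.5.* By (5.1) we may assume that $\ell\le\sqrt T$. By approximation we may also assume that $\Phi$ is a Lipschitz function of finitely many levels. Fix $r$, write $(n,z)=(n_r,z_r)$, and let $v=u_r-\mathbb Eu_r$, with $u$ as in Lemma 3.2.

Put $M=\lceil\ell^{1/2}T^{1/4}\rceil$, so that $\ell\le M\le C\sqrt L$. With $g=\bar G_n(z)$, define

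$$\zeta_m=rg+\frac mg=z+\frac{m-n}g,\qquad n\le m\le n+M .$$

Then $\bar G_m(\zeta_m)=g$. In the bulk, $\operatorname{Im}(1/g)$ is positive and of order one. So the triples $(m,r,\zeta_m)$ are regular, and $\ell_m=\operatorname{Im}\zeta_m$ is of order $\ell+m-n$.

For $n<m\le n+M$, apply (4.1) on level $m$ to the field $\xi\phi\chi$, built at the point $\zeta_{m-1}$. This field vanishes at contact. By Proposition 5.2(3),

$$|\mathbb E[v\operatorname{div}(\xi\phi\chi)]|\prec\|\nabla v\|. \tag{6.5}$$

Here $\bar S=(m-1)/g$, so (4.4) reads

$$\operatorname{div}(\xi\phi\chi)=\frac{m-1}r\Big(Z_m(\zeta_{m-1})-Z_{m-1}(\zeta_{m-1})+\frac{G_{m-1}(\zeta_{m-1})}g\Big)+W_m .$$

We have $\zeta_m-\zeta_{m-1}=1/g$. By Taylor's formula, (5.1) and Proposition 5.2(2), the right side therefore equals

$$\frac{m-1}r\big(Z_m(\zeta_m)-Z_{m-1}(\zeta_{m-1})\big)$$

up to a deterministic constant and an error $\prec\ell_m^{-3/2}$. Multiply (6.5) by $r/(m-1)$ and sum over $m$. The sum telescopes, and

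$$\big|\mathbb E\big[v\,\big(Z_{n+M}(\zeta_{n+M})-Z_n(z)\big)\big]\big|\prec M\|\nabla v\|+\ell^{-1/2}\|v\| .$$

This expectation is analytic in $z$, and the bound holds on a disc of radius $\frac12\operatorname{Im}z$ around $z$. We differentiate it by Cauchy's formula. The derivative $d\zeta_{n+M}/dz$ is bounded, and by (5.1) the fluctuation of $G_{n+M}(\zeta_{n+M})$ is $\prec1/M$. We arrive at

$$|\operatorname{Cov}(\ell G_n(r,z),\Phi)|\prec M\|\nabla u_r\|+\Big(\frac\ell M+\ell^{-1/2}\Big)\sqrt{\operatorname{Var}\Phi}.$$

Square this, average over $r$ and use (3.1). The result is

$$\Big(\frac{M^2}T+\frac{\ell^2}{M^2}+\frac1\ell\Big)\operatorname{Var}\Phi$$

times $CL^\varepsilon$, which is (2.3). ∎

## Appendix: Bounds on eigenvector overlaps

*Proof of Proposition 5.1.* We adapt the Schur complement argument for delocalization from [12]. Fix $\varepsilon>0$ and an integer $q\ge3$. Let $d=n-m$. We may assume that $d\ge L^\varepsilon$, since overlaps are at most $1$.

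Let $\Pi$ be the projection onto the last $d$ coordinates of $\mathbb C^n$, and let $e=e^m_k$. Then $H_ne=x^m_ke+b$ with $b=\Pi H_ne$. Let $H'$ be the compression of $H_n$ to $e^\perp$. Given $H_m$, the vector $b$ has $d$ independent complex Gaussian entries of variance $r$, and it is independent of $H'$.

Put $\rho=L^\varepsilon\omega_j$ and $\zeta=\gamma_j+i\rho$. Define

$$\mathcal R=(\zeta-H_n)^{-1},\qquad\mathcal R'=(\zeta-H')^{-1}\oplus0,$$

$$A=-\Pi(\operatorname{Im}\mathcal R)\Pi,\qquad A'=-\Pi(\operatorname{Im}\mathcal R')\Pi .$$

Both $A$ and $A'$ are positive semidefinite. Schur's formula gives $\langle e,\mathcal Re\rangle^{-1}=\zeta-x^m_k-\langle b,\mathcal R'b\rangle$. Taking imaginary parts,

$$|\langle e,\mathcal Re\rangle|\le\frac1{\langle b,A'b\rangle}. \tag{A.1}$$

Fix a set $I$ of $q$ consecutive indices containing $j$. We discard two events, each of probability smaller than any power of $L$. First, by rigidity we may assume that $|x^n_i-\gamma_j|\le\rho$ for all $i\in I$. Then

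$$-\operatorname{Im}\mathcal R\ge\frac1{2\rho}\sum_{i\in I}e^n_i(e^n_i)^*. \tag{A.2}$$

Second, the $e^n_i$ are columns of a Haar unitary matrix, and $d\ge L^\varepsilon$. So by Gaussian concentration we may assume that the Gram matrix of $(\Pi e^n_i)_{i\in I}$ is at least $d/2n$ times the identity.

Write $\lambda_1\ge\lambda_2\ge\cdots$ for eigenvalues. By (A.2), $\lambda_q(A)\ge d/(4n\rho)$. Since $\mathcal R-\mathcal R'$ has rank one, $A-A'$ has rank at most two. Hence

$$\lambda_{q-2}(A')\ge\lambda_q(A)\ge\frac d{4n\rho}.$$

Given $H_m$ and $H'$, the form $\langle b,A'b\rangle$ is at least $r\lambda_{q-2}(A')$ times a sum of $q-2$ independent standard exponentials. That sum exceeds $L^{-\varepsilon}$ except with probability at most $L^{-\varepsilon(q-2)}$. Outside the exceptional events, (A.1) and (A.2) give

$$|\langle e,e^n_j\rangle|^2\le\frac{2\rho}{\langle b,A'b\rangle}\le\frac{8n\rho^2L^\varepsilon}{rd}\le\frac{CL^{3\varepsilon}\omega_j^2}d .$$

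As $q$ is arbitrary and the overlap is at most $1$, the bound holds for all moments. ∎
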